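\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Tight}{\mathrm{Tight}}
\newcommand{\End}{\mathrm{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The isotopy problem for contact structures]
{The isotopy problem for contactomorphic contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a toroidal $3$-manifold, one contactomorphism class of tight contact
structures may split into infinitely many isotopy classes. We show that
for every closed tight contact $3$-manifold there is an algorithm that
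tells these classes apart, and hence decides whether a diffeomorphism is
isotopic to a contactomorphism. If the manifold is irreducible, the
mapping classes containing a contactomorphism form a separable subgroup
of the mapping class group. No assumption is made about fillability,
universal tightness or Giroux torsion.

The proof does not classify the contact structures in question. We use
the Kauffman bracket at an eighth root of unity to place their isotopy
classes in a finitely generated module over a commutative ring.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $Y$ is a closed, connected, oriented $3$-manifold. Contact
structures are positive and cooriented, and contactomorphisms respect
coorientations. We write $\Tight(Y)$ for the set of isotopy classes of
tight contact structures on $Y$, and $\Mod(Y)$ for the group of isotopy
classes of orientation-preserving diffeomorphisms. The orbits of
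$\Mod(Y)$ on $\Tight(Y)$ are the contactomorphism classes. By Gray
stability, the stabiliser $\Mod(Y)_\xi$ of $\xi$ consists of the mapping
classes that contain a contactomorphism of~$\xi$. For convex surfaces,
Giroux flexibility and Legendrian realisation see \cite{Gi91},
\cite{Ho1}.

Isotopy of overtwisted contact structures is a question about plane
fields~\cite{El89}. If $Y$ contains no incompressible torus, then
$\Tight(Y)$ is finite by the theorem of Colin, Giroux and
Honda~\cite{CGH09}. For irreducible toroidal $Y$ it is infinite
\cite{Co01}, \cite{HKM}, and a single orbit may be infinite as well. All
tight contact structures on $Y$ arise from a finite list by Lutz
modifications~\cite{CGH09}, but that result does not say which of the
modified structures are isotopic.

The answer is known where a classification is available, notably for
torus bundles and circle bundles \cite{Gi99}, \cite{Gi00}, \cite{Gi01},
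\cite{Ho2}; see also~\cite{GM}. In general there is no group-theoretic
reason why it should be computable. The group $\Mod(Y)$ can contain a
product of two non-abelian free groups, and such a product has finitely
generated subgroups with unsolvable membership problem~\cite{Mi}. We
shall see that the stabiliser of a contact structure never behaves in
this way. Recall that a subgroup is \emph{separable} if it is an
intersection of subgroups of finite index.

\begin{theorem}\label{main}
Let $\xi$ be a tight contact structure on $Y$.
\begin{itemize}
\item[(a)] If $Y$ is irreducible, the subgroup $\Mod(Y)_\xi$ of
$\Mod(Y)$ is separable and has solvable membership problem.
\item[(b)] For arbitrary $Y$, there is an algorithm that decides whether
two given contact structures on $Y$, each contactomorphic to $\xi$, are
isotopic.
\end{itemize}
\end{theorem}

In (a), mapping classes are given as words in a finite set of generators,
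cf.~\cite{Mc}. The input in (b) is specified at the end of this section.

Set $A=e^{\pi i/4}$. Let $V(Y)$ be the free $\Z[A]$-module with basis
$\Tight(Y)$. We write $[\xi]$ for the element defined by a contact
structure $\xi$, with $[\xi]=0$ if $\xi$ is overtwisted. The geometric
part of the paper is devoted to the following statement.

\begin{theorem}\label{module}
Let $Y\neq T^3$ be irreducible and $\xi$ a tight contact structure
on~$Y$. Then there are a subgroup $G\subset\Mod(Y)$ of finite index, a
$G$-invariant submodule $W\subset V(Y)$ containing $[\xi]$, and a
finitely generated commutative ring $R\subset\End(W)$ normalised by $G$,
such that $W$ is a finitely generated $R$-module.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Any tight contact structure on $T^3$ is contactomorphic to one of the
structures $\ker(\cos nt\,dx-\sin nt\,dy)$, $n\geq1$. The stabiliser of
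such a structure in $\mathrm{SL}_3(\Z)$ is that of the pair of classes
$\pm[dt]$; see \cite{Ka}, \cite{Gi99}. Membership can be read off the
matrix, and non-membership is detected modulo a large prime. So we may
assume that Theorem~\ref{module} applies.

Let $g\in G$ be such that $m=g[\xi]-[\xi]\neq0$. Choose a maximal ideal
$\mathfrak m\subset R$ containing the annihilator of~$m$. By Krull's
intersection theorem, $m\notin\mathfrak m^kW$ for some~$k$. As $R$ is a
finitely generated ring, $R/\mathfrak m^k$ is finite, and $R$ has only
finitely many ideals of any given finite index. Hence the intersection
$I$ of the $G$-conjugates of $\mathfrak m^k$ has finite index, and $G$
acts on the finite set $W/IW$. The stabiliser of the image of $[\xi]$
has finite index, contains $G\cap\Mod(Y)_\xi$, and does not contain~$g$.
Thus $G\cap\Mod(Y)_\xi$ is closed in the profinite topology of $G$, and
therefore in that of $\Mod(Y)$. The same is true of $\Mod(Y)_\xi$, which
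is a finite union of its cosets.

Next, choose generators $t_1,\dots,t_r$ of the ring $R$ and
$w_1,\dots,w_s$ of the module~$W$. By Hilbert's basis theorem, $W$ is
finitely presented over the polynomial ring over $\Z$ in $r$ variables.
Equality in such a module is decidable~\cite{BCM}. For each $g$ in a
finite symmetric generating set of $G$, record expressions for
$gt_ig^{-1}$ and $gw_l$. Record an expression for $[\xi]$ as well. The
formula
\[
g\Bigl(\sum_l q_l(t_1,\dots,t_r)\,w_l\Bigr)
=\sum_l q_l(gt_1g^{-1},\dots,gt_rg^{-1})\,gw_l
\]
allows us to compute $g[\xi]$ for any word $g$ in the generators of $G$,
and to compare it with~$[\xi]$.

Finally, any word in the generators of $\Mod(Y)$ can be rewritten as
$gc$, with $g\in G$ and $c$ one of finitely many coset representatives.
For each $c$ we record whether $c[\xi]\in G[\xi]$ and, if so, an element
of $G$ taking $[\xi]$ to $c[\xi]$. This solves the membership problem.
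\end{proof}

\subsection*{The algorithm}
Realise $Y$ as a Nash submanifold of a euclidean space, defined over the
real algebraic numbers; for this and the facts below see~\cite{BCR}. A
contact structure is given by the restriction to $Y$ of a polynomial
$1$-form with rational coefficients. Every isotopy class has such a
representative, and every mapping class contains a Nash diffeomorphism
defined over the real algebraic numbers.

By Tarski's theorem one can decide whether the segment between two
semi-algebraic $1$-forms consists of contact forms. By approximation and
Gray stability, two contact forms define isotopic structures if and only
if they are joined by a finite chain of such segments whose intermediate
vertices are rational polynomial forms. So an isotopy, if it exists, is
found by a search. The difficulty is to recognise that none exists.

\begin{proof}[Proof of Theorem~\ref{main}(b)]
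Let $Y=Y_1\#\cdots\#Y_k$ be a prime decomposition. By Colin~\cite{Co97},
the contact connected sum defines a bijection
\begin{equation}\label{sum}
\Tight(Y_1)\times\cdots\times\Tight(Y_k)\longrightarrow\Tight(Y).
\end{equation}
Contactomorphic tight structures have the same summands up to order and
contactomorphism~\cite{DG}. On each $Y_i$ fix one representative of every
contactomorphism class that occurs among the summands of~$\xi$, chosen
to be standard on the balls used for the connected sum. For irreducible
$Y_i$, fix generators of $\Mod(Y_i)$ supported away from these balls, and
regard them as diffeomorphisms of~$Y$. The summands $S^1\times S^2$ carry
only one tight structure~\cite{El92} and can be ignored.

Each input is isotopic to some
$(g_1\cdots g_k)_*(\zeta_1\#\cdots\#\zeta_k)$, where $\zeta_i$ is one of
our representatives and $g_i$ is a word in the generators for~$Y_i$. A
search produces such an expression. By \eqref{sum}, two expressions give
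isotopic structures precisely when $\zeta_i=\zeta_i'$ and
$g_i^{-1}g_i'\in\Mod(Y_i)_{\zeta_i}$ for all~$i$. This is decidable by
part~(a).
\end{proof}

Since the search also identifies the contactomorphism class within any
finite list, the same proof gives a little more.

\begin{corollary}\label{finite}
The isotopy problem is solvable on any finite union of contactomorphism
classes of tight contact structures on~$Y$. \qed
\end{corollary}

\begin{remark}
It is stated in \cite{CGH03}, where the proofs are only sketched, that
the tight contact structures on $Y$ of a given finite Giroux torsion form
finitely many contactomorphism classes. Granting this,
Corollary~\ref{finite} solves the isotopy problem on $Y$ for all tight
structures of torsion at most~$n$. In particular it covers all strongly
fillable ones, whose torsion vanishes~\cite{Ga}. None of our theorems
depends on that statement.
\end{remark}

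\begin{remark}
The algorithm depends on $(Y,\xi)$ through a finite amount of data, above
all a presentation of~$W$. We prove that these data exist, but we have no
procedure for computing them. Thus we do not obtain a single algorithm
for all contact $3$-manifolds at once.
\end{remark}

Section~\ref{skein} collects what we need about circle-invariant contact
structures and skein relations. The skein theory is known: the central
elements we use are due to Bonahon and Wong~\cite{BW} and L\^e~\cite{Le},
and the argument by leading terms follows \cite{AF}, \cite{PS}.
Separability of stabilisers in mapping class groups of surfaces was
proved, by a reduction to finite rings, by Leininger and
McReynolds~\cite{LM}. The contact-geometric step is taken in
Section~\ref{torus}. There we show that certain skein operators respect
\emph{every} isotopy of contact structures on $Y$, including isotopies
that destroy the circle symmetry. Theorem~\ref{module} is proved in
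Section~\ref{seifert}.

\section{Invariant contact structures and multicurves}\label{skein}

\subsection*{Contact structures on circle bundles}
Let $p\colon N\to\Sigma$ be a circle bundle with structure group
$\mathrm O(2)$ and oriented total space. The base is a compact connected
surface with non-empty boundary, possibly non-orientable. A contact form
is \emph{invariant} if locally it can be written as
$\alpha=\beta+u\,d\theta$, with $\theta$ a fibre coordinate and $\beta,u$
pulled back from~$\Sigma$. Globally, $u$ is a section of the orientation
line bundle of~$\Sigma$. The contact condition is
\begin{equation}\label{contact}
(u\,d\beta+\beta\wedge du)\wedge d\theta>0,
\end{equation}
so $u$ vanishes transversely.

Fix the germ along $\partial N$ of an invariant contact form for which
$u|_{\partial\Sigma}$ has a non-empty set $P$ of zeros, all
non-degenerate. A \emph{multicurve} is the zero set of a transverse
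section agreeing with $u$ near $\partial\Sigma$. The following facts go
back to Lutz~\cite{Lu} and Giroux~\cite{Gi01}. We indicate the proof,
since we need the relative and non-orientable version.

\begin{lemma}\label{lutz}
Let $C$ be a multicurve.
\begin{itemize}
\item[(i)] There is an invariant contact structure $\xi_C$ with the given
germ and with zero set~$C$. Its isotopy class rel boundary depends only
on that of~$C$.
\item[(ii)] If a component of $C$ bounds a disc, $\xi_C$ is overtwisted.
\item[(iii)] Let $\gamma$ be a two-sided simple closed curve meeting $C$
transversely in a non-empty set. Then $T_\gamma=p^{-1}(\gamma)$ is a
convex torus. Its dividing curves are fibres, one between any two
consecutive points of $\gamma\cap C$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Near $C$, choose $\beta$ with $\beta\wedge du\wedge d\theta>0$. Away
from $C$, condition \eqref{contact} says that the connection $\alpha/u$
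has positive curvature. On each component of $\{|u|\geq\varepsilon\}$ the
total curvature is prescribed by the boundary values. It tends to
$+\infty$ as $\varepsilon\to0$, because each component of
$\Sigma\setminus C$ is adjacent to~$C$. Hence the connection extends as
required. Two sections defining $C$ differ by a positive factor, and for
fixed $u$ condition \eqref{contact} is convex. Isotopies of $\Sigma$ lift
to $N$, so uniqueness follows from Gray stability.

(ii) Let $D$ be a disc slightly larger than one bounded by an innermost
component of~$C$. Since $C$ also contains an arc, the regions on both
sides of $\partial D$ are adjacent to~$C$. In the construction above we
may therefore require $\alpha/u=d\theta$ along $\partial D$, in a
trivialisation over~$D$. Then $D\times\{0\}$ is an overtwisted disc.

(iii) With $s$ a coordinate on $\gamma$, the characteristic foliation is
directed by $u\,\partial_s-\beta(\partial_s)\,\partial_\theta$. The
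fibres over the zeros of $u$ are alternately attracting and repelling,
and fibres between them divide the foliation.
\end{proof}

\subsection*{Skein operators}
Let $K$ be the free $\Z[A]$-module on the isotopy classes of multicurves,
modulo the span of those with a component bounding a disc.

A \emph{diagram} is a generically immersed $1$-manifold with boundary
$P$, with one of the two smoothings marked at each crossing. On an
oriented part of $\Sigma$ this amounts to the usual over- and
undercrossings. The \emph{bracket} of a diagram is the sum of all its
smoothings, with coefficient $A^{a-b}$ if $a$ marked and $b$ unmarked
smoothings are used. Since
\[ -A^2-A^{-2}=0, \]
setting contractible circles equal to zero is exactly Kauffman's
rule~\cite{Kau}. The bracket is therefore invariant under the second and
third Reidemeister moves.

\begin{definition}
Let $\gamma\subset\Sigma$ be a two-sided simple closed curve, and orient
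an annular neighbourhood of it. We define $z_\gamma(C)\in K$ as the
bracket of the diagram obtained by laying two parallel copies of $\gamma$
over~$C$.
\end{definition}

Every smoothing of this diagram is homologous to $C$ modulo~$2$, so it is
again a multicurve. The operator $z_\gamma$ depends only on the isotopy
class of~$\gamma$.

\begin{lemma}\label{commute}
The operator $z_\gamma$ is independent of the orientation of the annulus,
and any two such operators commute.
\end{lemma}

\begin{proof}
The operator $z_\gamma-2$ corresponds to decorating $\gamma$ with the
polynomial $x^2-2$, that is, to taking two parallel copies minus twice
the empty curve. Changing the crossing of this decorated curve with a
single strand changes the sign of the bracket \cite{BW}, \cite{Le}.
Indeed, it suffices to check this in a thin solid torus around $\gamma$
meeting only that strand, hence in an annulus with one radial arc. Let
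$v$ be the arc that winds once around the annulus. The core passing over,
respectively under, the radial arc has bracket
$A^{\pm1}v+A^{\mp1}v^{-1}$. The decorated core gives
$A^{\pm2}v^2+A^{\mp2}v^{-2}$, and $A^{-2}=-A^2$.

Reversing the orientation of the annulus changes all crossings of
$\gamma$ with~$C$. Their number is even, since the orientation bundle is
trivial over~$\gamma$. This proves the first claim.

The diagrams for $(z_\gamma-2)(z_\delta-2)C$ and
$(z_\delta-2)(z_\gamma-2)C$ differ only at points of $\gamma\cap\delta$.
At each such point the decorated curve $\delta$ contributes either two
strands or none, so the crossing changes produce no sign.
\end{proof}

\begin{lemma}\label{fg}
There are finitely many curves $\gamma$ such that $K$ is a finitely
generated module over the ring generated by $A$ and the
corresponding~$z_\gamma$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ with all vertices in $\partial\Sigma\setminus P$ and
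at most one point of $P$ on each boundary edge. The \emph{weight} of a
multicurve is its number of intersections with the interior edges. A
multicurve without contractible components can be isotoped, without
increasing its weight, so as to be normal: it meets each triangle in arcs
joining distinct sides.

Normal $1$-manifolds $C_x$ with boundary $P$ correspond to the
non-negative integer solutions $x$ of a linear system, the coordinates of
$x$ counting the arcs at the corners of the triangles. Solutions of the
associated homogeneous system describe closed normal $1$-manifolds.
Whether $C_x$ is a multicurve in our sense depends only on $x$
modulo~$2$.

Let $\gamma$ be a two-sided normal closed curve with coordinates~$c$. We
claim that
\begin{equation}\label{lead}
z_\gamma(C_x)=A^kC_{x+2c}+\text{terms of smaller weight}
\end{equation}
for some~$k$. Thicken the interior edges to strips. Arrange the diagram
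so that all crossings lie in the strips, at different levels, and all
strands run monotonically across the strips. At each crossing, one
smoothing lets the two strands continue and the other turns them back.
Taking the first smoothing everywhere gives $C_{x+2c}$. If the second is
taken somewhere, the parallel copy of the edge through that crossing
meets the result in two fewer points. This proves \eqref{lead}.

By Gordan's lemma, the homogeneous solutions are generated by finitely
many vectors $y_j$, and every solution has the form $x_0+\sum_j4n_jy_j$
with $n_j\geq0$ and $x_0$ in a finite set. The closed $1$-manifold with
coordinates $2y_j$ bounds a regular neighbourhood of the one with
coordinates $y_j$, so its components are two-sided. We take these
components as the curves~$\gamma$. Then $4y_j$ is a sum of the
corresponding vectors~$2c$. By \eqref{lead} and induction on the weight,
the multicurves among the $C_{x_0}$ generate~$K$.
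\end{proof}

\section{The operator associated with a torus}\label{torus}

\subsection*{A central family of layers}
Let $T$ be an oriented torus. In this subsection a \emph{dividing set} is
a non-empty union of disjoint essential curves on $T$, with alternating
signs on the complementary annuli. A \emph{layer} from $\Gamma_0$ to
$\Gamma_1$ is a contact structure on $T\times[0,1]$ with convex boundary
divided by $\Gamma_0$ and $\Gamma_1$, up to deformation through such
structures. By Giroux flexibility, layers can be stacked; they are the
morphisms of Honda's contact category, cf.~\cite{HT}. Let
$L(\Gamma_0,\Gamma_1)$ be the free $\Z[A]$-module on the tight layers,
with overtwisted layers set equal to zero.

Given $\Gamma$ with $2n$ components, write $T$ as a circle bundle over a
circle $B$ so that $\Gamma$ consists of fibres. The identity layer is the
invariant structure over the annulus $B\times[0,1]$ whose multicurve
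consists of $2n$ radial arcs. Apply $z_\gamma$ to this multicurve, with
$\gamma$ the core of the annulus. By Lemma~\ref{lutz} we obtain an
element
\[ z_\Gamma\in L(\Gamma,\Gamma). \]
Any two such bundle structures on $T$ are isotopic preserving $\Gamma$,
and the orientation of $B$ is irrelevant by Lemma~\ref{commute}. So
$z_\Gamma$ is well defined, and it is natural under
orientation-preserving diffeomorphisms of~$T$.

We use the following parts of the classification of tight layers. Let
$U$ denote $T^2\times\R$ with the contact form
$\alpha=\cos t\,dx-\sin t\,dy$. For $t\in\frac\pi2\Z$, let $T_t$ be a
convex perturbation of $T^2\times\{t\}$ with two dividing curves, chosen
$2\pi$-periodically in~$t$. Write $U[t,t']$ for the region between $T_t$
and~$T_{t'}$.

\begin{theorem}[{\cite[Sections 4 and 5]{Ho1}, cf.~\cite{Gi00}}]
\label{honda}
Every tight layer is a composite of non-rotative layers and basic slices.
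A non-rotative layer is invariant for a circle fibration in the direction
of its dividing curves. A basic slice is diffeomorphic to $U[0,\pi/2]$.
For given boundary data there are two basic slices, distinguished by a
sign. If two successive basic slices have boundary slopes that form a
triangle in the Farey tessellation, their union is tight only if their
signs agree. \qed
\end{theorem}

\begin{proposition}\label{central}
For every layer $b$ from $\Gamma_0$ to $\Gamma_1$ we have
$z_{\Gamma_1}b=b\,z_{\Gamma_0}$.
\end{proposition}

\begin{proof}
Both sides vanish if $b$ is overtwisted. The assertion is preserved under
composition of layers and, by naturality, under diffeomorphisms of
$T\times[0,1]$. If $b$ is invariant with multicurve $C$, both sides equal
$z_\gamma(C)$, since $\gamma$ can be moved from one end of the annulus to
the other. By Theorem~\ref{honda} it remains to consider $b=U[0,\pi/2]$.

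We first compute $z_\Gamma$ for two radial arcs. Let $v$ be the diagram
that shifts both arcs halfway around the annulus. Let $e_1$ and $e_2$ be
the two diagrams that join the inner end points around one half of the
annulus and the outer end points around the other half. One copy of the
core, laid over the two arcs, has bracket
\[ A^2(v-v^{-1})+e_1+e_2 . \]
The products $e_1e_2$ and $e_2e_1$ contain a contractible circle. A full
twist of the annulus has no effect on $e_j$, so $v-v^{-1}$ annihilates
$e_j$ on either side. Taking the square, we find
\begin{equation}\label{two}
z_\Gamma=2-v^2-v^{-2}+e_1^2+e_2^2 .
\end{equation}

The layers $v^{\pm2}$ are images of the identity layer under Dehn twists
along~$T$. Any such twist acts trivially on~$b$. Indeed, it can be
represented by a map
\[ (x,y,t)\longmapsto\bigl(x+kf(t),\,y+lf(t),\,t\bigr) \]
supported in the interior of~$b$. This map pulls $\alpha$ back to a form
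$\alpha+h(t)\,dt$, and all the forms $\alpha+\tau h(t)\,dt$,
$\tau\in[0,1]$, are contact. Hence the first three terms of \eqref{two}
cancel when composed with $b$ on either side.

To identify the last two terms, regard $U$ as invariant in the
$y$-direction. Its multicurve consists of the circles $t\in\pi\Z$. Take
$T_0=\{t=\varepsilon\sin x\}$. Then the multicurve of $U[0,2\pi]$
consists of one half of the circle $t=0$, the circle $t=\pi$, and the
opposite half of the circle $t=2\pi$. This is one of the diagrams
$e_j^2$. The other describes the region between
$t=\pi-\varepsilon\sin x$ and $t=3\pi-\varepsilon\sin x$. Up to a
translation, that is the same layer with its coorientation reversed, so
its basic slices have the opposite sign. By symmetry, the same
description holds at~$T_{\pi/2}$.

Thus one of the two remaining terms of $z_{\Gamma_1}b$ is $U[0,5\pi/2]$.
In the other term, $b$ is followed by a basic slice of the opposite sign,
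whose far slope we may choose to be the third vertex of a Farey triangle
containing the two slopes of~$b$. That term is overtwisted by
Theorem~\ref{honda}. Hence $z_{\Gamma_1}b=U[0,5\pi/2]$. In the same way,
$b\,z_{\Gamma_0}=U[-2\pi,\pi/2]$. These layers agree by periodicity.
\end{proof}

\subsection*{Independence of the position of the torus}
Let $\xi$ be any contact structure on $Y$, and $T\subset Y$ an oriented
convex torus. If its dividing set $\Gamma$ has no contractible component,
replace an invariant collar of $T$ by the linear combination~$z_\Gamma$.
This defines an element $z_T(\xi)\in V(Y)$. If $\Gamma$ has a
contractible component, set $z_T(\xi)=0$.

\begin{proposition}\label{operator}
The element $z_T(\xi)$ depends only on the smooth isotopy class of $T$
and the isotopy class of~$\xi$. It vanishes if $\xi$ is overtwisted.
Consequently there is a linear map $z_T\colon V(Y)\to V(Y)$ with
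$z_T[\xi]=z_T(\xi)$ for all contact structures~$\xi$.
\end{proposition}

\begin{proof}
Suppose first that the convex tori $T$ and $T'$ are disjoint and bound a
product region~$b$. If $b$ is tight, neither dividing set has a
contractible component, by Giroux's criterion. Then
$z_T(\xi)=z_{T'}(\xi)$ by Proposition~\ref{central}. If $b$ is
overtwisted, both elements vanish, since the collars can be chosen
disjoint from an overtwisted disc.

Any two isotopic convex tori are connected by a finite sequence of such
pairs. This is Colin's discretisation of isotopies~\cite{Co97}: during a
short time interval, the moving torus remains disjoint from, and parallel
to, a fixed push-off, and the finitely many tori so obtained can be
perturbed to be convex. This proves independence of the position of~$T$.
Independence of the representative of $\xi$ follows by Gray stability.

If $\xi$ is overtwisted, isotope $T$ off an overtwisted disc and make it
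convex. Every term of $z_T(\xi)$ then contains that disc.
\end{proof}

\begin{corollary}\label{descend}
Let $N\subset Y$ be a circle bundle as in Section~\ref{skein}. Fix a
contact structure on the complement of $N$ that extends the chosen germ
along~$\partial N$, and let $\pi\colon K\to V(Y)$ be the linear map given
by filling in $\xi_C$. Then $\pi\circ z_\gamma=z_{T_\gamma}\circ\pi$ for
every two-sided simple closed curve~$\gamma$.
\end{corollary}

\begin{proof}
The map $\pi$ is well defined by Lemma~\ref{lutz}. Given $C$, isotope
$\gamma$ so that it meets $C$ transversely in a non-empty set. Then
$T_\gamma$ is convex, and the two sides agree on $C$ by the definition
of~$z_\Gamma$.
\end{proof}

\section{Contact structures on the Seifert pieces}\label{seifert}

\subsection*{A subgroup of finite index}
Let $N=N_1\sqcup\dots\sqcup N_q\subset Y$ be a union of circle bundles
$p\colon N_j\to\Sigma_j$ as in Section~\ref{skein}, where no $\Sigma_j$
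is a disc. Write $G_N\subset\Mod(Y)$ for the subgroup generated by the
Dehn twists, in all directions, along the tori $T_\gamma\subset N$. These
twists are represented by bundle automorphisms of $N$ that are the
identity near~$\partial N$.

\begin{lemma}\label{johannson}
If $Y\neq T^3$ is irreducible and contains an incompressible torus, then
$N$ can be chosen so that $G_N$ has finite index in $\Mod(Y)$.
\end{lemma}

\begin{proof}
By Johannson~\cite[Corollary~27.6]{Jo}, the Dehn twists along
incompressible tori generate a subgroup of finite index. Take for $N$
thin collars of the tori in the JSJ decomposition, with any circle
fibration, together with the Seifert pieces, slightly shrunk. From the
latter remove neighbourhoods of the singular fibres and of one regular
fibre. Every incompressible torus is isotopic to some $T_\gamma$, unless
$Y$ is Seifert fibred and the torus is horizontal. In that case $Y$ is
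flat.

A flat manifold with $b_1=1$ is a torus bundle with monodromy
$\phi\neq1$ of finite order. We use the Seifert fibration given by the
suspension of~$\phi$. A horizontal torus is then isotopic to the fibre
torus. The twists along it form a normal subgroup of $\Mod(Y)$, which is
a quotient of the finite group $\operatorname{coker}(\phi-1)$. So $G_N$
still has finite index. The only remaining flat manifold is the one with
$b_1=0$, and its mapping class group is finite.
\end{proof}

\subsection*{A normal form}
The next proposition uses the arguments of Giroux~\cite{Gi01} and
Honda~\cite{Ho2} for circle bundles. We need them only near a spine of
each~$\Sigma_j$.

\begin{proposition}\label{normal}
Every tight contact structure on $Y$ is isotopic to one that, on each
$N_j$, is either tangent to the fibres, or invariant with a multicurve
meeting $\partial\Sigma_j$ transversely in a non-empty set.
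\end{proposition}

\begin{proof}
Pick a fibre $L_j$ in the interior of each~$N_j$. Consider the contact
structures in the given isotopy class for which every $L_j$ is
Legendrian, with twisting $-n_j\leq0$ relative to the framing given by
the fibration. Choose one with $\sum_jn_j$ minimal. The isotopies below
are supported near a single $N_j$, so we can treat each $j$ separately
and drop the index.

Suppose that $n>0$. Over a disc $D$ around $p(L)$ we may assume that the
contact structure is $\ker(\cos n\theta\,dx-\sin n\theta\,dy)$. Attach
disjoint arcs $e$ to $D$ so that $\Sigma$ is a regular neighbourhood of
the union. The annuli $p^{-1}(e)$ can be made convex by a perturbation
fixed near their boundary. Suppose one of them has a boundary-parallel
dividing arc. Then it has a non-isolating core circle meeting the
dividing set in fewer than $2n$ points. Its Legendrian realisation is
isotopic to $L$ in $N$ and has twisting in $(-n,0]$, contrary to
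minimality. So each dividing set consists of $2n$ arcs running across the
annulus. By Giroux flexibility and a further isotopy, all fibres of these
annuli become Legendrian, with the standard characteristic foliation.
Since the characteristic foliation determines the germ, the contact
structure can be made tangent to the fibres over a neighbourhood of $D$
and the arcs.

Now suppose that $n=0$. Near $L$ we may assume that the contact structure
is $\ker(dx+y\,d\theta)$. Choose $D$ just below the line $y=0$, and let
both ends of each arc $e$ cross this line transversely on leaving~$D$.
The annulus over the part of $e$ between these two crossings has
Legendrian boundary of twisting zero, and is invariant near its boundary.
Make it convex by a perturbation fixed near the boundary. By tightness,
its dividing set consists of essential circles. Giroux flexibility and an
isotopy make its characteristic foliation rotationally invariant, and
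then the contact germ can be made invariant as well. A thin regular
neighbourhood of $D$ and the arcs can be chosen with boundary transverse
to the multicurve. That boundary meets the line $y=0$.

In either case, expand the regular neighbourhood to all of $\Sigma$, and
lift this to an isotopy through bundle maps.
\end{proof}

\subsection*{Proof of Theorem~\ref{module}}
If $Y$ contains no incompressible torus, $\Tight(Y)$ is
finite~\cite{CGH09}. We then take $G=\Mod(Y)$, $W=V(Y)$ and $R=\Z[A]$.

Otherwise choose $N$ as in Lemma~\ref{johannson}, set $G=G_N$, and put
$\xi$ in the form of Proposition~\ref{normal}. Let $\mathcal F$ be the
set of contact structures that agree with $\xi$ outside $N$ and near
$\partial N$, and that are of the same type as $\xi$, invariant or
tangent to the fibres, on each~$N_j$. Let $W\subset V(Y)$ be the span of
their classes. The bundle automorphisms generating $G$ preserve
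$\mathcal F$, so $W$ is $G$-invariant.

We associate with each piece a module $K_j$ and a commuting family of
operators on it. If $\xi$ is invariant on $N_j$, we take the module of
multicurves on $\Sigma_j$ with the operators~$z_\gamma$.

If $\xi$ is tangent to the fibres of $N_j$, it is the pull-back of the
canonical contact structure under a fibrewise covering
$N_j\to ST^*\Sigma_j$ of degree~$n_j$. The same holds for all members of
$\mathcal F$, and homotopic coverings give isotopic contact structures.
The space of coverings of the circle of a given degree is homotopy
equivalent to a circle. So the homotopy classes of fibrewise coverings
with our boundary values form an affine space under the finitely
generated abelian group
\[ E_j=H^1(\Sigma_j,\partial\Sigma_j;\Z^w), \]
where $\Z^w$ is the orientation local system. Let $K_j$ be the free
$\Z[A]$-module on this affine space. The group $E_j$ is also the group of
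isotopy classes of fibrewise rotations of $N_j$ that are trivial near the
boundary, and we take these diffeomorphisms as operators. Up to sign,
they act by the translations in $n_jE_j$, so they have finitely many
orbits.

Gluing the pieces defines a surjection
\[ K_1\otimes\dots\otimes K_q\longrightarrow W . \]
All our operators descend to~$W$. For the elements of $E_j$ this is
clear, since they are induced by diffeomorphisms of~$Y$. For the
$z_\gamma$ it follows from Corollary~\ref{descend}. Let
$R\subset\End(W)$ be the ring generated by $A$ and all these operators.

Operators belonging to different pieces act on different tensor factors.
Together with Lemma~\ref{commute}, this shows that $R$ is commutative.
Conjugation by a generator of $G$ permutes the $z_\gamma$ and preserves
each $E_j$, so $G$ normalises~$R$.

By Lemma~\ref{fg} and the finiteness of the set of $E_j$-orbits, $W$ is a
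finitely generated module over a finitely generated subring
$R_0\subset R$. As $R$ is commutative, it lies in $\End_{R_0}(W)$, which
is a finitely generated module over the Noetherian ring~$R_0$. Hence $R$
is itself a finitely generated ring. \qed

\begin{thebibliography}{99}

\bibitem{AF} N.~Abdiel and C.~Frohman, The localized skein algebra is
Frobenius, \emph{Algebr. Geom. Topol.} \textbf{17} (2017).

\bibitem{BCM} G.~Baumslag, F.~B. Cannonito and C.~F. Miller III,
Computable algebra and group embeddings, \emph{J. Algebra} \textbf{69}
(1981).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real Algebraic
Geometry}, Springer, 1998.

\bibitem{BW} F.~Bonahon and H.~Wong, Representations of the Kauffman
bracket skein algebra I: invariants and miraculous cancellations,
\emph{Invent. Math.} \textbf{204} (2016).

\bibitem{Co97} V.~Colin, Chirurgies d'indice un et isotopies de sph\`eres
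dans les vari\'et\'es de contact tendues, \emph{C. R. Acad. Sci. Paris
S\'er. I} \textbf{324} (1997).

\bibitem{Co01} V.~Colin, Une infinit\'e de structures de contact tendues
sur les vari\'et\'es toro\"{\i}dales, \emph{Comment. Math. Helv.}
\textbf{76} (2001).

\bibitem{CGH03} V.~Colin, E.~Giroux and K.~Honda, On the coarse
classification of tight contact structures, in \emph{Topology and
Geometry of Manifolds}, Proc. Sympos. Pure Math. \textbf{71}, Amer. Math.
Soc., 2003.

\bibitem{CGH09} V.~Colin, E.~Giroux and K.~Honda, Finitude homotopique et
isotopique des structures de contact tendues, \emph{Publ. Math. Inst.
Hautes \'Etudes Sci.} \textbf{109} (2009).

\bibitem{DG} F.~Ding and H.~Geiges, A unique decomposition theorem for
tight contact $3$-manifolds, \emph{Enseign. Math.} \textbf{53} (2007).

\bibitem{El89} Y.~Eliashberg, Classification of overtwisted contact
structures on $3$-manifolds, \emph{Invent. Math.} \textbf{98} (1989).

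\bibitem{El92} Y.~Eliashberg, Contact $3$-manifolds twenty years since
J.~Martinet's work, \emph{Ann. Inst. Fourier} \textbf{42} (1992).

\bibitem{Ga} D.~T. Gay, Four-dimensional symplectic cobordisms containing
three-handles, \emph{Geom. Topol.} \textbf{10} (2006).

\bibitem{Gi91} E.~Giroux, Convexit\'e en topologie de contact,
\emph{Comment. Math. Helv.} \textbf{66} (1991).

\bibitem{Gi99} E.~Giroux, Une infinit\'e de structures de contact tendues
sur les vari\'et\'es toriques, \emph{Invent. Math.} \textbf{135} (1999).

\bibitem{Gi00} E.~Giroux, Structures de contact en dimension trois et
bifurcations des feuilletages de surfaces, \emph{Invent. Math.}
\textbf{141} (2000).

\bibitem{Gi01} E.~Giroux, Structures de contact sur les vari\'et\'es
fibr\'ees en cercles au-dessus d'une surface, \emph{Comment. Math. Helv.}
\textbf{76} (2001).

\bibitem{GM} E.~Giroux and P.~Massot, On the contact mapping class group
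of Legendrian circle bundles, \emph{Compos. Math.} \textbf{153} (2017).

\bibitem{Ho1} K.~Honda, On the classification of tight contact
structures~I, \emph{Geom. Topol.} \textbf{4} (2000).

\bibitem{Ho2} K.~Honda, On the classification of tight contact
structures~II, \emph{J. Differential Geom.} \textbf{55} (2000).

\bibitem{HKM} K.~Honda, W.~H. Kazez and G.~Mati\'c, Convex decomposition
theory, \emph{Int. Math. Res. Not.} (2002).

\bibitem{HT} K.~Honda and Y.~Tian, Contact categories of disks,
\emph{J. Symplectic Geom.} \textbf{20} (2022).

\bibitem{Jo} K.~Johannson, \emph{Homotopy Equivalences of $3$-Manifolds
with Boundaries}, Lecture Notes in Math. \textbf{761}, Springer, 1979.

\bibitem{Ka} Y.~Kanda, The classification of tight contact structures on
the $3$-torus, \emph{Comm. Anal. Geom.} \textbf{5} (1997).

\bibitem{Kau} L.~H. Kauffman, State models and the Jones polynomial,
\emph{Topology} \textbf{26} (1987).

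\bibitem{Le} T.~T.~Q. L\^e, On Kauffman bracket skein modules at roots of
unity, \emph{Algebr. Geom. Topol.} \textbf{15} (2015).

\bibitem{LM} C.~J. Leininger and D.~B. McReynolds, Separable subgroups of
mapping class groups, \emph{Topology Appl.} \textbf{154} (2007).

\bibitem{Lu} R.~Lutz, Structures de contact sur les fibr\'es principaux
en cercles de dimension trois, \emph{Ann. Inst. Fourier} \textbf{27}
(1977).

\bibitem{Mc} D.~McCullough, Virtually geometrically finite mapping class
groups of $3$-manifolds, \emph{J. Differential Geom.} \textbf{33} (1991).

\bibitem{Mi} K.~A. Mihailova, The occurrence problem for direct products
of groups, \emph{Dokl. Akad. Nauk SSSR} \textbf{119} (1958).

\bibitem{PS} J.~H. Przytycki and A.~S. Sikora, Skein algebras of
surfaces, \emph{Trans. Amer. Math. Soc.} \textbf{371} (2019).

\end{thebibliography}

\end{document}
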